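\documentclass[11pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=30mm]{geometry}
\usepackage{microtype,enumitem,titlesec}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.6em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\rH}{\mathsf H}
\newcommand{\rV}{\mathsf V}

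\title{Uniqueness of the vacuum for $\theta\neq\pi$ in the\\
massive Schwinger and sine-Gordon models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional massive sine-Gordon model with vacuum
angle $\theta$ has no first-order phase transition for $\theta\ne\pi$,
at any mass and any coupling, when $4\pi\le\beta<8\pi$. The value
$\beta=4\pi$ is the massive Schwinger model. In every continuum limit,
the vacuum energy is continuously differentiable off the line
$\theta=\pi$, and the vacuum is unique there. Along the line
$\theta=\pi$ the energy is continuously differentiable in the mass, so
there is no latent heat at the endpoint of the transition line predicted
by Coleman. Uniqueness was previously known for small coupling and for
$\theta=0$. The proof is geometric. Two distinct phases would force the
set where one field exceeds an independent copy to cross large annuli.
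This set is dominated by the positive set of the difference of the
fields at angles $\pi$ and $0$. The difference is symmetric about $\pi$
and is a Gaussian free field at short distances. Its height gap is at
least $2\pi$ exactly when $\beta\ge4\pi$, and this bounds the crossing
probability away from one at every scale.
\end{abstract}

\section{Introduction and main result}

We study the phases of the massive sine-Gordon model in two dimensions,
at arbitrary coupling and in the continuum limit. We prove that for
$4\pi\le\beta<8\pi$ a first-order transition can occur only at the vacuum
angle $\theta=\pi$, and that there is no latent heat along this line.
Radu~\cite{Radu}, extending the work of Bauerschmidt and
Bodineau~\cite{BB}, proved a logarithmic Sobolev inequality for this model
for all $\beta<8\pi$. Its constant is uniform in the volume when the
coupling is small. At large coupling, any statement uniform in the volume
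depends on where the phase transitions are.

The expected answer goes back to Coleman~\cite{Coleman}. At $\beta=4\pi$
the model is the bosonized form of quantum electrodynamics in two
dimensions with a massive fermion, the massive Schwinger
model~\cite{CJS}. Other values of $\beta$ add a Thirring interaction. In
the accepted phase diagram, the electric field jumps at $\theta=\pi$ when
the fermion is heavy. This line of jumps ends at a continuous transition,
and the vacuum is unique everywhere else. The picture rests on expansions
at the two extremes of the coupling and on numerical work;
see~\cite{Byrnes} and~\cite[Section~2.1]{DGPS}. Our result covers the
whole range of couplings. We take the bosonized measure as the definition
of the model.

Let $\eps,L,m,z>0$, with $L/\eps$ an even integer, and let
$\Lambda=(\Z/(L/\eps)\Z)^2$. The scalar product $(f,g)$ and the norms
$\|f\|_p$ are unweighted sums over $\Lambda$, and $\Delta$ is the
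nearest-neighbour Laplacian. With $\alpha=2-\beta/(4\pi)$ and
$\theta\in\R$, define
\begin{equation}\label{eq:model}
 d\nu_{\theta,m}(\phi)=\frac1{Z(\theta,m)}
 \exp\Big[-\frac{(\phi,-\Delta\phi)+\eps^2m^2\|\phi-\theta\|_2^2}{2\beta}
 +2z\eps^\alpha\sum_x\cos\phi_x\Big]\prod_xd\phi_x .
\end{equation}
In the variable $\varphi=(\phi-\theta)/\sqrt\beta$, the density is
proportional to $e^{-\frac12(\varphi,A\varphi)-V_0(\varphi)}$, where
\begin{equation}\label{eq:AV}
 A=-\Delta+\eps^2m^2,\qquad
 V_0(\varphi)=-2z\eps^\alpha\sum_x\cos(\sqrt\beta\varphi_x+\theta).
\end{equation}
The two signs of the coupling in~\cite{BB,Radu} are the angles $\theta=0$
and $\theta=\pi$. In the Schwinger model, $m$ is proportional to the
charge and $z$ to the fermion mass. We write $\nu(f)$ for expectation.

The vacuum energy density, measured from its value at $\theta=0$, is
\begin{equation}\label{eq:energy}
 E_{\eps,L}(\theta,m)=-\frac1{L^2}\log\frac{Z(\theta,m)}{Z(0,m)},
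 \qquad
 \partial_\theta E_{\eps,L}
 =\frac{m^2}\beta\bigl(\theta-\nu_{\theta,m}(\phi_0)\bigr).
\end{equation}
It is even and $2\pi$-periodic in $\theta$, and its derivative is
proportional to the mean electric field. We show in
Section~\ref{sec:reduction} that these functions are locally Lipschitz in
$(\theta,m)$, uniformly for small $\eps$ and large $L$. Hence every
sequence with $\eps_k\to0$ and $L_k\to\infty$ has a subsequence along
which $E_{\eps_k,L_k}$ converges locally uniformly. We call any such limit
$E$ a \emph{continuum limit}. No relation between $\eps_k$ and $L_k$ is
required.

\begin{theorem}\label{thm:main}
Let $4\pi\le\beta<8\pi$ and $z>0$, and let $E$ be a continuum limit.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $E$ is continuously differentiable on
$\{(\theta,m):\theta\notin\pi+2\pi\Z,\ m>0\}$.
\item The function $m\mapsto E(\pi,m)$ is continuously differentiable on
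$(0,\infty)$.
\end{enumerate}
\end{theorem}

Varying $m$ covers all values of the dimensionless coupling
$zm^{-\alpha}$. Thus the only possible first-order singularity in the
whole phase diagram is a jump of the electric field across $\theta=\pi$.

The first assertion gives uniqueness of the vacuum. To state it, we allow
the angle in~\eqref{eq:model} to be a function $\vartheta$ of the site.
This includes a small uniform perturbation, and a background field of
bounded strength along the boundary of a box. Let $\bar\nu_{\vartheta,m}$
be the average of $\nu_{\vartheta,m}$ over translations. We view $\phi$ as
the random distribution $\phi(f)=\eps^2\sum_xf(\eps x)\phi_x$, for
$f\in C_c^\infty(\R^2)$.

\begin{corollary}\label{cor:vacuum}
Let $4\pi\le\beta<8\pi$ and $m,z>0$. Every sequence with $\eps_k\to0$ and
$L_k\to\infty$ has a subsequence, and a family of laws $\nu^\infty_\theta$
indexed by $\theta\notin\pi+2\pi\Z$, with the following property. If the
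functions $\vartheta_k$ are uniformly bounded and
$|\Lambda|^{-1}\|\vartheta_k-\theta\|_1\to0$, then
$\bar\nu_{\vartheta_k,m}$ converges to $\nu^\infty_\theta$. Each
$\nu^\infty_\theta$ is translation invariant and ergodic, and depends
continuously on $\theta$.
\end{corollary}

By Herbst's argument, a logarithmic Sobolev inequality uniform in cutoff
and volume forces $E$ to be differentiable in $\theta$.
Theorem~\ref{thm:main} shows that this obstruction is absent for
$\theta\ne\pi$. We do not prove the inequality itself, or a mass gap. We
also do not decide for which $m$ the jump at $\theta=\pi$ is present,
whether it vanishes continuously, or whether different sequences give the
same limit. The method does not apply for $\beta<4\pi$.

\subsection{The estimates needed for uniqueness}
Take two independent fields $\phi,\phi'$ with the same parameters but
different behaviour far away, and put $w=\phi-\phi'$. Exchanging the
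fields on a bounded component of $\{w\ne0\}$ preserves their joint law.
The first field can therefore have a larger mean than the second only if
$\{w>0\}$ reaches far away.

For $\theta\in[0,\pi]$, monotonicity in the angle bounds $w$ by the
difference of the fields at angles $\pi$ and $0$. These are the two angles
at which the model has a reflection symmetry, and so this difference has
the same law as its reflection $2\pi-w$. A horizontal crossing by
$\{w>0\}$ is then as likely as a vertical crossing by $\{w<2\pi\}$.

For a continuous function, both crossings could occur. For a free field
they exclude each other when the two levels are close enough. The reason
is that the two sides of a level line of the standard Gaussian free field
differ by the height gap $2\lambda=\sqrt{\pi/2}$ of Schramm and
Sheffield~\cite{SS}. At short distances $w/\sqrt{2\beta}$ is such a
field, and
\begin{equation}\label{eq:threshold}
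 \frac{2\pi}{\sqrt{2\beta}}\le2\lambda
 \quad\Longleftrightarrow\quad\beta\ge4\pi .
\end{equation}
In this range each crossing has probability at most $\frac12+o(1)$, at
every physical scale and whatever the coupling. An ultraviolet property of
the field thus restricts its infrared behaviour. The Schwinger model is
the case of equality in~\eqref{eq:threshold}. It requires a further
estimate, showing that a small shift of the field has a small effect on
increasing events.

Earlier uniqueness results for the model concern small
coupling~\cite{FSeiler,BB,GM,Radu}, or $\theta=0$, where correlation
inequalities of Ginibre type apply~\cite{FPark}. For the $\varphi^4$
model, transitions away from the symmetric point are excluded by the
Lee--Yang theorem~\cite{SG}. We know of no such theorem for the angle
in~\eqref{eq:model}. The passage from differentiability to uniqueness for
ferromagnetic fields is classical; see~\cite{FSimon}.

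The exchange of two copies is the disagreement percolation of van den
Berg~\cite{vdB}, in the form of Sheffield's cluster
swapping~\cite{Sheffield}. H\"aggstr\"om~\cite{Haggstrom} combined
disagreement percolation with planarity and symmetry to prove uniqueness
for a hard-core lattice gas. We use Lupu's metric graph~\cite{Lupu}, the
convergence theorem of Aru, Lupu and Sep\'ulveda~\cite{ALS1,ALS2}, and the
crossing theorem of K\"ohler-Schindler and Tassion~\cite{KT}. Our coupling
with the free field follows that of Bauerschmidt and Hofstetter~\cite{BH}
for $\beta<6\pi$. Its only renormalization input is the Hessian bound
of~\cite{Radu}. As far as we know, the use of the height gap to exclude
phase coexistence is new.

Section~\ref{sec:reduction} derives the results from a regularity estimate
and a crossing estimate. These are proved in Sections~\ref{sec:free}
and~\ref{sec:crossing}.

\section{Reduction to regularity and crossing estimates}
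\label{sec:reduction}

We fix $\beta$ and $z$. Constants are uniform for $(\theta,m)$ in a
compact subset of $\R\times(0,\infty)$, for small $\eps$ and large $L$.
Distances $d(x,y)$ and the boxes $B_R=[-R,R]^2$ are in physical units. For
a set $B$ of sites, $\av g_B$ is the average of $g$ over $B$, and
$|B|=\eps^2\#B$ is its area. We write $t_\pm=\max\{\pm t,0\}$.

The coupling between sites is ferromagnetic. Hence $\nu_{\theta,m}$ is
positively associated and increases stochastically with $\theta$, also
when $\theta$ depends on the site. By symmetry,
$\nu_{\theta,m}(\phi_0)=\theta$ for $\theta\in\pi\Z$, and so
\begin{equation}\label{eq:lip}
 |\nu_{\theta,m}(\phi_0)-\theta|\le\pi,\qquad
 |\partial_\theta E_{\eps,L}|\le\pi m^2/\beta .
\end{equation}
For constant parameters, including $z=0$, the measure is reflection
positive. The chessboard estimate~\cite{FILS}, \cite[Theorem~5.8]{Biskup}
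then gives, for nonnegative functions $f_x$,
\begin{equation}\label{eq:chess}
 \nu\Big(\prod_xf_x(\phi_x)\Big)
 \le\prod_x\nu\Big(\prod_yf_x(\phi_y)\Big)^{1/|\Lambda|}.
\end{equation}

The first estimate compares $\varphi$ with a free field. Let $\Gamma$ be
the centred Gaussian field with covariance $(-\Delta+\eps^2)^{-1}$, and
put $\sigma^2=\E\Gamma_0^2$.

\begin{proposition}\label{prop:coupling}
Let $0<\beta<8\pi$. The field $\varphi$ under $\nu_{\theta,m}$ can be
coupled with $\Gamma$ so that $\Psi=\varphi-\Gamma$ satisfies, for every
$p<\infty$,
\begin{equation}\label{eq:holder}
 \|\Psi_x\|_{L^p}\le C_p,\qquad
 \|\Psi_x-\Psi_y\|_{L^p}\le C_p\,d(x,y)^{\alpha/4}.
\end{equation}
\end{proposition}

For the second estimate, take independent fields $\phi,\phi'$ and put
$w=\phi-\phi'$. Given the fields, declare each edge $xy$ independently to
be a \emph{bond} with probability
\begin{equation}\label{eq:bond}
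 \bigl(1-e^{-w_xw_y/\beta}\bigr)\mathbf 1_{\{w_xw_y>0\}} .
\end{equation}
A bond is \emph{open} if $w$ is positive at its ends. Let $\mathcal C_R$
be the event that no open path joins $B_R$ to the complement of $B_{2R}$.

\begin{proposition}\label{prop:block}
There is a universal $c_0>0$ with the following property. Let
$4\pi\le\beta<8\pi$, $\theta,\theta'\in[0,\pi]$ and $m,m',z,R>0$. If
$\phi$ and $\phi'$ have laws $\nu_{\theta,m}$ and $\nu_{\theta',m'}$, then
\[
 \liminf_{\eps\to0,\ L\to\infty}\Prob(\mathcal C_R)\ge c_0 .
\]
\end{proposition}

On the event $\mathcal C_R$ we can transform one field into the other,
apart from an error of definite sign.

\begin{lemma}\label{lem:exchange}
Let $\phi,\phi'$ be independent, with laws of the form~\eqref{eq:model} in
which $\theta$ and $m$ may depend on the site. Suppose their parameters
agree in $B_{2R}$. There is a field $\tilde\phi$ on the same probability
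space, with the law of $\phi$, such that for $B\subset B_R$,
\begin{equation}\label{eq:exchange}
 \E\bigl[\mathbf 1_{\mathcal C_R}\av{|\tilde\phi-\phi'|}_B\bigr]
 \le\E\bigl(\av{\phi-\phi'}_B\bigr)_- .
\end{equation}
\end{lemma}
\begin{proof}
Given $\phi+\phi'$ and $|w|$, the signs of $w$ form an Ising model with
couplings $|w_xw_y|/(2\beta)$ and no external field in $B_{2R}$. The
bonds~\eqref{eq:bond} are its Fortuin--Kasteleyn bonds. Let $\mathcal K$
be the union of the bond clusters which are not contained in $B_{2R}$.
Exchanging $\phi$ and $\phi'$ outside $\mathcal K$ flips all other
clusters, and so preserves the joint law. It also preserves $\mathcal K$
and $\mathcal C_R$, since $\mathcal C_R$ is the event that $w<0$ on
$\mathcal K\cap B_R$.

Let $\tilde\phi$ be the first field after this exchange. Then
$\tilde\phi-\phi'=w\mathbf 1_{\mathcal K}$, and
$\E[\mathbf 1_{\mathcal C_R}\av{w\mathbf 1_{\mathcal K^c}}_B]=0$ by
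antisymmetry. The left side of~\eqref{eq:exchange} therefore equals
$-\E[\mathbf 1_{\mathcal C_R}\av w_B]$, which is at most the right side.
\end{proof}

The derivative in the mass involves the square of the field, which is not
continuous in $L^1$. We approximate it by the square of local averages.
Call a square \emph{dyadic} if it has $2^n\times2^n$ sites. On a dyadic
square, let $\Pi_r$ replace a function by its averages over the dyadic
subsquares of side $r$. The next lemma is deduced from
Proposition~\ref{prop:coupling} in Appendix~\ref{app:gauss}.

\begin{lemma}\label{lem:wick}
Let $B$ be a dyadic square with side in $[1,L/2]$, and let $r\le1$ be the
side of a dyadic square. Put $\sigma_r^2=\E\av{(\Pi_r\Gamma)^2}_B$. Then
\[
 \nu_{\theta,m}\bigl|\av{\varphi^2-\sigma^2}_B
       -\av{(\Pi_r\varphi)^2-\sigma_r^2}_B\bigr|\le Cr^{\alpha/4}.
\]
Moreover, $\sigma_r^2$ and each moment of $\Pi_r\varphi$ are bounded when
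$r$ is bounded away from zero.
\end{lemma}

Taking $\frac12<r\le1$ gives
$|\nu_{\theta,m}(\varphi_0^2)-\sigma^2|\le C$. Consequently the pressure
\[
 F_{\eps,L}(\theta,m)=\frac1{L^2}\log\frac{Z(\theta,m)}{Z(0,1)}
                      +\tfrac12(m^2-1)\sigma^2
\]
has bounded derivative in $m^2$. By~\eqref{eq:lip} it also has bounded
derivative in $\theta$. Since
$E_{\eps,L}(\theta,m)=F_{\eps,L}(0,m)-F_{\eps,L}(\theta,m)$, this proves
the Lipschitz bound used to define $E$.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming
Propositions~\ref{prop:coupling} and~\ref{prop:block}]
After passing to a subsequence, $F_{\eps_k,L_k}$ converges locally
uniformly to a function $F$. It suffices to prove both assertions for
$F$. Fix $m>0$ and, by symmetry, $\theta\in[0,\pi]$. For a set $B$, put
\[
 X_B=\av{\phi-\theta}_B,\qquad
 Y_B=\av{(\phi-\theta)^2}_B-\beta\sigma^2 .
\]
For small $a,b$, let $\nu^{a,b}$ be $\nu_{\theta,m}$ tilted by
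$e^{L^2(aX_\Lambda+bY_\Lambda)}$, and let $e^{L^2G_k(a,b)}$ be the
normalization. Completing the square gives
$\nu^{a,b}=\nu_{\theta_1,m_1}$, where $m_1^2=m^2-2\beta b$ and
$\theta_1=\theta+\beta a/m_1^2$. The convex functions $G_k$ are uniformly
Lipschitz near zero and converge to
\[
 G(a,b)=F(\theta_1,m_1)-F(\theta,m)
        +\frac{m_1^2}{2\beta}(\theta_1-\theta)^2 .
\]
Let $x^-\le x^+$ and $y^-\le y^+$ be the one-sided derivatives of $G$ at
zero in $a$ and in $b$. A convex function whose partial derivatives exist
on an open set is continuously differentiable there. It is thus enough to
show that $x^-=x^+$ for $\theta<\pi$, and that $y^-=y^+$ for
$\theta\le\pi$.

At $\theta=0$ the first equality is elementary. The function
$e^{2z\eps^\alpha\cos}$ has positive Fourier coefficients, which gives
$E_{\eps,L}(t,m)\ge0$ for all $t$. Jensen's inequality gives
$E_{\eps,L}(t,m)\le m^2t^2/(2\beta)$. Hence $E(\cdot,m)$ is differentiable
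at zero.

\emph{Concentration.} By~\eqref{eq:chess}, for small $t,u$ and every set
$B$,
\begin{equation}\label{eq:expmoment}
 \nu^{a,b}\bigl(e^{|B|(tX_B+uY_B)}\bigr)
 \le e^{|B|[G_k(a+t,b+u)-G_k(a,b)]}.
\end{equation}
From now on $B$ is a largest dyadic square in $B_R$, and we omit it from
$X$ and $Y$. We consider parameters $(a,b)$ which depend on $s>0$ and tend
to zero with $s$. An arrow denotes convergence in $L^1$ when we let first
$k\to\infty$, then $s\to0$ and then $R\to\infty$, taking upper limits at
each stage. Since $v_+\le e^v$, \eqref{eq:expmoment} implies for $t>0$
that
\[
 \nu^{a,b}\Big(X-\frac{G_k(a+t,b)-G_k(a,b)}t\Big)_+\le\frac1{t|B|}.
\]
Take the three limits and then let $t\to0$. With the analogous bounds for
the other tails, we obtain
\begin{equation}\label{eq:tails}
 (X-x^+)_+\to0,\quad (X-x^-)_-\to0,\quad
 (Y-y^+)_+\to0,\quad (Y-y^-)_-\to0 .
\end{equation}
In particular, $X\to x^+$ as soon as the mean of $X$ is asymptotically at
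least $x^+$. The same holds for the other three values.

We now choose independent fields $\phi,\phi'$ with the following
parameters $(a,b)$, and write $X',Y'$ for the observables of $\phi'$.
\[
\begin{array}{llll}
 \text{(A)}&0<\theta<\pi:&\phi\text{ has }(s,0),&\phi'\text{ has }(-s,0);\\
 \text{(B)}&0\le\theta<\pi:&\phi\text{ has }(0,-s),&\phi'\text{ has }(0,s);\\
 \text{(C)}&\theta=\pi:&\phi\text{ has }(0,-s),&\phi'\text{ has }(-s^2,s).
\end{array}
\]
All the angles lie in $[0,\pi]$ for small $s$. The means of $X$ and $Y$
are the partial derivatives of $G_k$. In case (A), convexity therefore
gives $X\to x^+$ and $X'\to x^-$. We treat case (B) after (A), so that
$x^-=x^+$ is already known. Then $X'\to x^-$ by~\eqref{eq:tails}, and
convexity gives $Y\to y^-$ and $Y'\to y^+$.

These three limits also hold in case (C). The argument for $Y$ is
unchanged, and
\[
 \partial_bG_k(-s^2,s)\ge\frac{G_k(-s^2,s)-G_k(-s^2,0)}s
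 \ge\frac{G_k(0,s)}s-Cs
\]
gives $Y'\to y^+$. The variables $\pi-\phi'_x$ form an even ferromagnet in
a nonnegative field. By Griffiths' second inequality~\cite{Ginibre}, their
mean increases with $b$. Hence
$\partial_aG_k(-s^2,s)\le\partial_aG_k(-s^2,0)$, and convexity gives
$X'\to x^-$. In all three cases, \eqref{eq:tails} now shows that
\begin{equation}\label{eq:negpart}
 (X-X')_-\le(X-x^-)_-+|X'-x^-|\to0 .
\end{equation}

\emph{Exchange.} Remove the tilt from both laws inside $B_{2R}$. By
\eqref{eq:expmoment}, $X_{B_{2R}}$ and $Y_{B_{2R}}$ have exponential
moments which are bounded for fixed $R$. The density of the modified law
therefore tends to one in $L^2$ as $s\to0$, uniformly in $k$. For fixed
$R$ and $r$, the observables in this proof are bounded in $L^2$. So the
modification changes neither the limits above nor the bounds of
Proposition~\ref{prop:block} and Lemma~\ref{lem:wick}.
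Lemma~\ref{lem:exchange} and~\eqref{eq:negpart} now give a copy
$\tilde\phi$ of $\phi$ such that
\begin{equation}\label{eq:close}
 \mathbf 1_{\mathcal C_R}\av{|\tilde\phi-\phi'|}_B\to0,\qquad
 \Prob(\mathcal C_R)\ge c_0-o(1).
\end{equation}
In case (A), the averages of $\tilde\phi-\theta$ and $\phi'-\theta$ tend
to $x^+$ and $x^-$. Thus $x^+=x^-$.

In cases (B) and (C), fix $r_0\le1$ and choose a dyadic side
$r\in(r_0/2,r_0]$. Lemma~\ref{lem:wick} shows that $Y$ equals
$\av{(\Pi_r\phi-\theta)^2}_B-\beta\sigma_r^2$, up to an error
$Cr_0^{\alpha/4}$ in $L^1$. The same is true for $\phi'$, because
$\av{(\phi'-\Pi_r\phi')^2}_B$ is unchanged by adding a constant to the
field. Replace the square by $\min\{(\cdot)^2,K^2\}$. By the bound on
fourth moments, this costs $C(r_0)K^{-2}$ in $L^1$. The resulting averages
for $\tilde\phi$ and $\phi'$ differ by at most
$2K\av{|\tilde\phi-\phi'|}_B$. Hence~\eqref{eq:close} gives
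\[
 c_0|y^+-y^-|\le Cr_0^{\alpha/4}+C(r_0)K^{-2}.
\]
Letting $K\to\infty$ and then $r_0\to0$ proves $y^+=y^-$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vacuum}]
Pass to a subsequence along which the pressure converges. Let
$M_k(\vartheta)=\bar\nu_{\vartheta,m}(\phi_0)$ and $h=m^2/\beta$. The
function
\[
 \mathcal P_k(\vartheta)=\frac1{hL^2}
 \log\nu_{0,m}\bigl(e^{h\eps^2(\vartheta,\phi)}\bigr)
\]
is convex. Its partial derivatives are
$|\Lambda|^{-1}\nu_{\vartheta,m}(\phi_x)$, and
$|\nu_{\vartheta,m}(\phi_x)|\le\|\vartheta\|_\infty+\pi$ by monotonicity.
If $\vartheta_k$ is as in the statement, then
$\mathcal P_k(\vartheta_k+t)$ and $\mathcal P_k(\theta+t)$ have the same
limit for each $t\in\R$. By Theorem~\ref{thm:main} this limit is
differentiable at $t=0$. Convexity gives
\[
 M_k(\vartheta_k)\to M(\theta)=\theta-h^{-1}\partial_\theta E(\theta,m),
\]
and $M$ is continuous off $\pi+2\pi\Z$. For $\vartheta\le\vartheta'$, a
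monotone coupling gives
\begin{equation}\label{eq:monotone}
 \bigl|\bar\nu_{\vartheta',m}(e^{i\phi(f)})
       -\bar\nu_{\vartheta,m}(e^{i\phi(f)})\bigr|
 \le C_f\bigl(M_k(\vartheta')-M_k(\vartheta)\bigr).
\end{equation}
Proposition~\ref{prop:coupling} gives tightness, so we may assume that
$\nu_{\theta,m}$ converges for rational $\theta$. By~\eqref{eq:monotone}
it then converges for every $\theta\notin\pi+2\pi\Z$, and the limit is
continuous in $\theta$. Comparing both $\vartheta_k$ and $\theta$ with
$\max\{\vartheta_k,\theta\}$ shows that $\bar\nu_{\vartheta_k,m}$ has the
same limit.

The limit is translation invariant and positively associated. By
\eqref{eq:tails} at $(a,b)=0$ and the moment bounds, the variance of the
average of $\phi$ over a large square tends to zero. Hence, for
$f,g\ge0$, the nonnegative covariances
$\Cov(\phi(f),\phi(g(\cdot-x)))$ tend to zero on average over $x$. Positive
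association gives Newman's inequality~\cite{Newman},
$|\Cov(e^{i\phi(f)},e^{i\phi(g)})|\le C\Cov(\phi(f_1),\phi(g_1))$ whenever
$|f|\le f_1$ and $|g|\le g_1$. Ergodicity follows.
\end{proof}

\section{Comparison with the free field}\label{sec:free}

We prove Proposition~\ref{prop:coupling} and the shift estimate needed at
$\beta=4\pi$. Let $\mathbf E_\Sigma$ denote centred Gaussian expectation
with covariance $\Sigma$. With $A$ and $V_0$ as in~\eqref{eq:AV}, define
\[
 Q_t=e^{-tA/2},\qquad C_t=\int_0^te^{-sA}\,ds,\qquad
 e^{-U_t(\varphi)}=\mathbf E_{C_t}e^{-V_0(Q_t\varphi+\zeta)} .
\]
The diffusion length is $\ell_t=\sqrt{1+t}$ in lattice units and
$r_t=\eps\ell_t$ in physical units. We use the following
result~\cite[Proposition~2.1]{Radu}. For $0<\beta<8\pi$ there are
$c_\beta,C_\beta>0$ such that
\begin{equation}\label{eq:hessian}
 \sup_\varphi\|\Hess U_t(\varphi)\|_{\mathrm{op}}
 \le\kappa_t:=C_\beta z\,\ell_t^{-2}r_t^\alpha
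 \quad\text{if }r_t\le c_\beta\min\{m^{-1},L\},\ zr_t^\alpha\le c_\beta .
\end{equation}
It applies to every $\theta$, since the angle only translates the argument
of $U_t$. Fix a length $r_*\le1$ satisfying these conditions, assume
$\eps\le r_*/2$, and define $t_*$ by $r_{t_*}=r_*$.

\subsection{The drift of the Polchinski flow}
Let $\mu_t$ be the probability measure with density proportional to
$e^{-\frac12(\varphi,A\varphi)-U_t(\varphi)}$. The Hessian bound gives no
direct control of $\nabla U_t$. We obtain this control from reflection
positivity.

\begin{lemma}\label{lem:drift}
For $0\le t\le t_*$ and $f,g\in\R^\Lambda$,
\[
 \mu_t\bigl(e^{(g,\nabla U_t)}\bigr)
 \le e^{\frac12\kappa_t\|g\|_2^2+C\eps^2\|g\|_1},\qquad
 \mu_t\bigl(e^{(f,\varphi)}\bigr)
 \le e^{\frac12(f,A^{-1}f)+C\|f\|_1}.
\]
\end{lemma}
\begin{proof}
For $\psi\in\R^\Lambda$, put
\[
 \mathcal Z(\psi)=\mathbf E_{A^{-1}}
 \exp\Big[2z\eps^\alpha\sum_x\cos(\sqrt\beta\varphi_x+\psi_x)\Big].
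\]
For constant $\psi$ this equals
$\mathcal Z(0)e^{-L^2E_{\eps,L}(\psi,m)}$. The chessboard estimate for the
Gaussian measure and~\eqref{eq:lip} therefore give
\[
 \mathcal Z(\theta+\psi)\le\mathcal Z(\theta)e^{C\eps^2\|\psi\|_1}
 \qquad\text{for all }\psi\in\R^\Lambda .
\]
Since $Q_tA^{-1}Q_t+C_t=A^{-1}$, we have
$\mathbf E_{A^{-1}}e^{-U_t(\varphi+g)}=\mathcal Z(\theta+\sqrt\beta Q_tg)$.
Divide by the value at $g=0$ and use $\|Q_tg\|_1\le\|g\|_1$. Writing the
ratio with and without a change of variables gives
\[
 \mu_t\bigl(e^{U_t(\varphi)-U_t(\varphi+g)}\bigr)
 =\mu_t\bigl(e^{(Ag,\varphi)-\frac12(g,Ag)}\bigr)
 \le e^{C\eps^2\|g\|_1}.
\]
Taylor's formula and~\eqref{eq:hessian}, with $-g$ in place of $g$, prove
the first bound. For the second, take $g=A^{-1}f$ and use
$\eps^2m^2\|A^{-1}f\|_1\le\|f\|_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
We use the stochastic form of the Polchinski flow~\cite[Section~4]{BBD},
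\cite{BH}. Let $Q_{t_*}^{-1}\varphi^{t_*}$ have law $\mu_{t_*}$. With an
independent Brownian motion $W$ in $\R^\Lambda$, solve towards decreasing
$t$ the equation
\begin{equation}\label{eq:sde}
 \varphi^t=\varphi^{t_*}+\int_t^{t_*}Q_s\,dW_s-\int_t^{t_*}b_s\,ds,
 \qquad b_s=Q_s\nabla U_s(Q_s^{-1}\varphi^s).
\end{equation}
Then $Q_t^{-1}\varphi^t$ has law $\mu_t$, and $\varphi^0$ has the law of
$\varphi$ under $\nu_{\theta,m}$. For each $t\le t_*$,
\begin{equation}\label{eq:split}
 \varphi^0=\varphi^t+N_t-J_t,\qquad
 N_t=\int_0^tQ_s\,dW_s,\qquad J_t=\int_0^tb_s\,ds ,
\end{equation}
where $N_t$ is Gaussian with covariance $C_t$ and independent of
$\varphi^t$.

Applying Lemma~\ref{lem:drift} to positive and negative multiples of $g$
gives
\[
 \|(g,\nabla U_s)\|_{L^p(\mu_s)}
 \le C_p\bigl(\kappa_s^{1/2}\|g\|_2+\eps^2\|g\|_1\bigr).
\]
Take $g=Q_se_x$ or $g=Q_s(e_x-e_y)$, where $e_x$ is a coordinate vector.
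The heat-kernel bounds~\eqref{eq:heat} and $\eps^2=\ell_s^{-2}r_s^2$ give
\[
 \|b_s(x)\|_{L^p}\le C_p\ell_s^{-2}r_s^{\alpha/2},\qquad
 \|b_s(x)-b_s(y)\|_{L^p}
 \le C_p\ell_s^{-2}r_s^{\alpha/2}\min\{1,d(x,y)/r_s\}.
\]
Bound the minimum by $(d(x,y)/r_s)^{\alpha/4}$. Since
$\int_0^t\ell_s^{-2}r_s^{\alpha/4}ds\le Cr_t^{\alpha/4}$, we obtain
\begin{equation}\label{eq:J}
 \|J_t(x)\|_{L^p}\le C_pr_t^{\alpha/4},\qquad
 \|J_t(x)-J_t(y)\|_{L^p}\le C_pr_t^{\alpha/4}d(x,y)^{\alpha/4}.
\end{equation}

The field $\varphi^{t_*}$ also satisfies~\eqref{eq:holder}. This follows
from the second bound of Lemma~\ref{lem:drift}, with $f$ a multiple of
$Q_{t_*}e_x$ or $Q_{t_*}(e_x-e_y)$, and from $A\ge\eps^2m^2$. Finally,
$N_{t_*}$ can be coupled with $\Gamma$ so that their difference
satisfies~\eqref{eq:holder}; see Appendix~\ref{app:gauss}. Take $t=t_*$
in~\eqref{eq:split}.
\end{proof}

\subsection{Small shifts in the Schwinger model}
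At $\beta=4\pi$, a direct bound on the entropy of a shifted field diverges
logarithmically with the cutoff. We therefore shift only the field above a
small scale $r$. The remaining error is a power of $r$, which is enough
for monotone functions.

\begin{lemma}\label{lem:shift}
Let $\beta=4\pi$ and $R>0$. Then
\[
 \lim_{\delta\downarrow0}\ \limsup_{\eps\to0,\ L\to\infty}\ \sup_f\
 \nu_{\theta,m}\bigl(f(\varphi)-f(\varphi-\delta)\bigr)=0,
\]
where the supremum is over increasing functions of the field in $B_R$ with
values in $[0,1]$.
\end{lemma}
\begin{proof}
Choose a nonnegative function $g$, smooth and compactly supported in
physical units, such that $v=Q_{t_*}g\ge1$ on $B_R$. Then
$\|g\|_2^2\le C\eps^{-2}$ and $(g,Ag)\le C$. Fix a small $r>0$, define $t$
by $r_t=r$, and put $\delta=r^{1/8}$.

We bound the relative entropy of the process
$(\varphi^s+\delta v)_{t\le s\le t_*}$ with respect to
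$(\varphi^s)_{t\le s\le t_*}$. At the initial time $t_*$, it is the
entropy of $\mu_{t_*}$ shifted by $\delta g$. Expand the Hamiltonian of
$\mu_{t_*}$ to second order. Its derivative has mean zero, so this entropy
is at most
\[
 \tfrac12\delta^2\bigl[(g,Ag)+\kappa_{t_*}\|g\|_2^2\bigr]\le C\delta^2 .
\]
Since $Q_s^{-1}v=Q_{t_*-s}g$, Girsanov's formula for~\eqref{eq:sde} bounds
the remaining entropy by
\[
 \frac12\int_t^{t_*}\kappa_s^2\delta^2\|Q_{t_*-s}g\|_2^2\,ds
 \le C\delta^2\int_t^{t_*}\frac{ds}{1+s}\le C\delta^2\log(r_*/r).
\]
Here we used $\alpha=1$, so that $\kappa_s\le C\eps/\ell_s$. Put
$\hat\varphi=\varphi^t+N_t$. By Pinsker's inequality, the total variation
distance between $\hat\varphi+\delta v$ and $\hat\varphi$ tends to zero as
$r\to0$, uniformly in $\eps\le r$ and $L$.

Kolmogorov's criterion and~\eqref{eq:J} give
$\E\sup_{B_R}|J_t|\le Cr^{1/4}$. Thus
$|\varphi^0-\hat\varphi|\le\delta/4$ on $B_R$ with probability
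$1-O(r^{1/8})$. Up to errors which vanish with $r$, uniformly in $f$,
\[
 \E f(\varphi^0)\le\E f(\hat\varphi+\tfrac\delta4)
 \le\E f(\hat\varphi+\delta v-\tfrac{3\delta}4)
 \le\E f(\hat\varphi-\tfrac{3\delta}4)
 \le\E f(\varphi^0-\tfrac\delta2).\qedhere
\]
\end{proof}

\section{Crossing estimates}\label{sec:crossing}

We measure lengths in units of a fixed physical scale and round the sides
of rectangles to the lattice. Put
\[
 \Omega=(-3,3)^2,\qquad \rH=[-2,2]\times[-1,1],\qquad
 \rV=[-1,1]\times[-2,2].
\]
The \emph{metric graph} is the union of the lattice edges, viewed as
segments in the plane. A subset \emph{crosses} $\rH$ or $\rV$ if it
contains a path in that rectangle joining the two short sides. Functions
on the vertices are extended linearly to the edges, unless we say
otherwise.

\subsection{The height gap}
Let $\tilde\Gamma$ be the lattice free field in $\Omega$ with covariance
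$(-\Delta)^{-1}$ and zero boundary values, extended to the edges by
independent standard Brownian bridges~\cite{Lupu}. Let
$\lambda=\sqrt{\pi/8}$. Let $u$ be discrete harmonic in $\Omega$, with
value $2\lambda$ on the bottom and left sides and $0$ on the other two.

For a function $\xi$ on the metric graph, let $\mathcal A_+(\xi)$ be the
set of points joined to $\partial\Omega$ by a path on which $\xi\ge0$.
Define $\mathcal A_-(\xi)$ in the same way with the condition
$\xi\le2\lambda$. We use two results of Aru, Lupu and Sep\'ulveda.

\begin{enumerate}[label=\textup{(\alph*)}]
\item As $\eps\to0$, the sets
$\mathcal A_\pm(\tilde\Gamma+u)\cup\partial\Omega$ converge in law for the
Hausdorff distance, jointly with the field. Their limits are first passage
sets, and are measurable functions of the limiting
field~\cite[Section~4]{ALS2}. The level line of the limiting field at
height $\lambda$ is an $\mathrm{SLE}_4$ curve. It divides $\Omega$ into two
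Jordan domains $\Omega_\pm$. Inside $\Omega$, the limit of $\mathcal A_\pm$
is contained in $\overline{\Omega_\pm}$; see~\cite[Section~4]{ALS1}
and~\cite[Section~5.2]{ALS2}.
\item If $v\ge0$ is discrete harmonic, then $\mathcal A_+(\tilde\Gamma+v)$
can be coupled to contain a Poisson process of random walk excursions from
$\partial\Omega$ to itself. Its intensity is the excursion measure,
weighted by $\frac12v(x)v(y)$ for endpoints
$x,y$~\cite[Section~2]{ALS2}.
\end{enumerate}

The next lemma turns (a) into a statement about crossings in the bulk. It
allows a continuous perturbation which may depend on the field.

\begin{lemma}\label{lem:gap}
Let $\Psi_\eps$ be random functions, coupled in any way with
$\tilde\Gamma$, which are tight for uniform convergence on $\rH\cup\rV$
and have continuous limits. If $b-a<2\lambda$, then as $\eps\to0$,
\[
 \Prob\bigl(\{\tilde\Gamma+\Psi_\eps>a\}\text{ crosses }\rH
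 \text{ and }\{\tilde\Gamma+\Psi_\eps<b\}\text{ crosses }\rV\bigr)\to0 .
\]
\end{lemma}
\begin{proof}
Write $\xi\in\mathcal X$ if $\{\xi\ge0\}$ crosses $\rH$ and
$\{\xi\le2\lambda\}$ crosses $\rV$. Write $\xi\in\mathcal Y$ if
$\mathcal A_+(\xi)$ crosses $\rH$ and $\mathcal A_-(\xi)$ crosses $\rV$.

We first show that, for each $\psi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:Y}
 \Prob(\tilde\Gamma+u+\psi\in\mathcal Y)\to0 .
\end{equation}
The Dirichlet energy of $\psi$ is bounded uniformly in $\eps$. By the
Cameron--Martin formula and Cauchy--Schwarz, we may therefore take
$\psi=0$. Suppose~\eqref{eq:Y} fails, and take a Hausdorff limit of the
crossing paths along a subsequence. By (a), with positive probability
there are compact connected sets $K_+\subset\rH\cap\overline{\Omega_+}$
and $K_-\subset\rV\cap\overline{\Omega_-}$, each meeting both short sides
of its rectangle. Each $\overline{\Omega_\pm}$ is homeomorphic to a closed
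disc. We can thus move $K_\pm$ into $\Omega_\pm$ by a continuous map
arbitrarily close to the identity. The images are disjoint. But one
crosses a slightly enlarged copy of $[-1,1]^2$ horizontally and the other
crosses it vertically, which is impossible.

We next connect bulk crossings to the boundary and show that
\begin{equation}\label{eq:X}
 \Prob(\tilde\Gamma+u+\psi\in\mathcal X)\to0 .
\end{equation}
Consider the rectangles
\[
 T_+=[-\tfrac74,-\tfrac54]\times[-3,1],\qquad
 T_-=[-1,3]\times[\tfrac54,\tfrac74].
\]
The sets $T_+$ and $\rV\cup T_-$ are at positive distance, as are $T_-$
and $\rH\cup T_+$. Fix $\eta>0$, and measure height from the bottom of
$\Omega$.

The excursions which start and end on the bottom of $T_+$, stay in $T_+$
and reach height $2\delta$ have measure at least $c/\delta$, for small
$\eps$. Choose $\delta$ so small that $\psi$ vanishes within distance
$\delta$ of $\partial\Omega$, and that (b) with $v=u$ provides such a path
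in $\{\tilde\Gamma+u\ge0\}$ with probability at least $1-\eta$.

Now apply (b) with $v=u+K$. The excursions which cross a given rectangle
in a given direction have measure bounded below uniformly in small $\eps$.
For large $K$, with probability at least $1-\eta$, the set
$\{\tilde\Gamma+u\ge-K\}$ therefore contains two further paths. One
crosses horizontally the part of $T_+$ between heights $\delta$ and
$2\delta$. The other crosses vertically the part of $T_+$ above height
$\delta$.

Choose $0\le\psi_+\in C_c^\infty(\Omega)$ which vanishes on $\rV\cup T_-$
and satisfies $\psi+\psi_+\ge K$ on the part of $T_+$ above height
$\delta$. With probability at least $1-2\eta$, the three paths join the
bottom of $T_+$ to its top within $\{\tilde\Gamma+u+\psi+\psi_+\ge0\}$.
The resulting path meets every crossing of $\rH$.

The reflection $(x_1,x_2)\mapsto(-x_2,-x_1)$, together with
$\xi\mapsto2\lambda-\xi$, gives the corresponding construction in $T_-$.
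It uses a function $\psi_-\ge0$ vanishing on $\rH\cup T_+$. Adding
$\psi_+-\psi_-$ preserves both crossings in $\mathcal X$, so
\[
 \Prob(\tilde\Gamma+u+\psi\in\mathcal X)
 \le\Prob(\tilde\Gamma+u+\psi+\psi_+-\psi_-\in\mathcal Y)+4\eta .
\]
Thus~\eqref{eq:Y} implies~\eqref{eq:X}.

Finally, put $2\tau=2\lambda-(b-a)>0$. By tightness there are finitely
many $\psi_j\in C_c^\infty(\Omega)$ such that, with probability at least
$1-\eta$, one of them satisfies
\[
 0\le u+\psi_j-(\Psi_\eps-a)\le2\tau\qquad\text{on }\rH\cup\rV .
\]
For this $j$, the event in the statement implies
$\tilde\Gamma+u+\psi_j\in\mathcal X$. Apply~\eqref{eq:X} to each $\psi_j$
and let $\eta\to0$.
\end{proof}

\subsection{Completion of the estimates}
We apply the lemma to the difference of the two symmetric models.

\begin{proof}[Proof of Proposition~\ref{prop:block}]
The conditional probability that an edge is open increases with $w$. The
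open edges are therefore positively associated. Their law increases with
$\theta$ and decreases with $\theta'$, so we may take $\theta=\pi$ and
$\theta'=0$.

Extend $w$ to the edges by independent Brownian bridges with variance
$2\beta$ per edge. A bridge between values of the same sign avoids zero
with probability~\eqref{eq:bond}. We may thus realize the open edges as
those on which $w>0$. The fields $2\pi-\phi$ and $-\phi'$ have the laws of
$\phi$ and $\phi'$. Hence $2\pi-w$ has the law of $w$. Together with a
quarter turn, this gives for every $\delta\ge0$
\begin{equation}\label{eq:sym}
 \begin{aligned}
 2\,\Prob(\{w>\delta\}\text{ crosses }\rH)
 \le1+\Prob\bigl(&\{w>\delta\}\text{ crosses }\rH\\
 &\text{and }\{w<2\pi-\delta\}\text{ crosses }\rV\bigr).
 \end{aligned}
\end{equation}

Apply Proposition~\ref{prop:coupling} independently to the two fields.
With Kolmogorov's criterion and the Gaussian comparison of
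Appendix~\ref{app:gauss}, it gives a coupling in which
\[
 w/\sqrt{2\beta}=\tilde\Gamma+\Psi_\eps\qquad\text{on }\rH\cup\rV,
\]
with $\Psi_\eps$ as in Lemma~\ref{lem:gap}. Both sides use the same
bridges. The last probability in~\eqref{eq:sym} therefore tends to zero
whenever
\[
 (2\pi-2\delta)/\sqrt{2\beta}<\sqrt{\pi/2}.
\]
For $\beta>4\pi$ this holds with $\delta=0$. For $\beta=4\pi$ it holds for
every $\delta>0$, and we let $\delta\to0$ using Lemma~\ref{lem:shift}. The
lemma applies because the conditional probability of a crossing, given
$\phi$, is an increasing function of $\phi$ in a fixed box. In both cases,
at every physical scale,
\begin{equation}\label{eq:half}
 \limsup_{\eps\to0,\ L\to\infty}
 \Prob(\text{an open path crosses }\rH)\le\tfrac12 .
\end{equation}

It remains to pass from a rectangle to an annulus. Extend the edge
configuration periodically to $\Z^2$, and call a dual edge present if it
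crosses an edge which is not open. The dual edges are positively
associated, and their law is invariant under the symmetries of the
lattice. For such a process, K\"ohler-Schindler and
Tassion~\cite[Theorem~1]{KT} prove the following. For each $\rho\ge1$
there is a universal increasing homeomorphism $f_\rho$ of $[0,1]$ such
that, if a rectangle of aspect ratio $\rho$ is crossed in the short
direction with probability $p$, then it is crossed in the long direction
with probability at least $f_\rho(p)$.

Apply~\eqref{eq:half} with unit length $R/4$. By planar duality, for small
$\eps$ and large $L$, a rectangle of size $R\times R/2$ has a dual crossing
in the short direction with probability at least $\frac13$. The same then
holds for a rectangle of size $4R\times R/2$, which consequently has a
dual crossing in the long direction with probability at least
$f_8(\frac13)$. Long crossings of four such rectangles, centred at distance
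$3R/2$ from the origin, contain a dual circuit in $B_{2R}\setminus B_R$
which surrounds $B_R$. This circuit implies $\mathcal C_R$. Positive
association proves the proposition with $c_0=f_8(\frac13)^4$.
\end{proof}

\appendix
\section{Gaussian estimates}\label{app:gauss}

For $t\le t_*$, the standard heat-kernel estimates on the torus, as
in~\cite[Lemma~A.1]{Radu}, give
\begin{equation}\label{eq:heat}
 \|Q_te_x\|_1+\ell_t\|Q_te_x\|_2\le C,\qquad
 \|Q_t(e_x-e_y)\|_1+\ell_t\|Q_t(e_x-e_y)\|_2\le C\frac{d(x,y)}{r_t}.
\end{equation}

We used two comparisons between Gaussian fields. First, each of
$A^{-1}-C_{t_*}$ and $A^{-1}-(-\Delta+\eps^2)^{-1}$ has a definite sign,
and its Fourier multiplier is bounded by $C\eps^2(|p|^2+\eps^2)^{-2}$. A
Gaussian field whose covariance satisfies this bound has bounded variance.
Its increments have variance at most $Cd^2\log(2+1/d)$ at distance $d$.
Adding such independent fields couples $N_{t_*}$ with $\Gamma$, with a
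difference satisfying~\eqref{eq:holder}.

Second, $\Gamma$ can be coupled with the zero-boundary massless field in
$\Omega$ so that the difference is tight, with continuous limits, on
compact subsets of $\Omega$. By the Markov property, $\Gamma$ is the sum of
a zero-boundary massive field and an independent solution of
$(-\Delta+\eps^2)h=0$. The solution has bounded variance on compact
subsets, and interior gradient estimates give its tightness. The massless
zero-boundary field is the sum of the massive one and an independent
Gaussian field with covariance at most $\eps^2(-\Delta)^{-2}$. The
increments of the latter again have variance at most $Cd^2\log(2+1/d)$.

\begin{proof}[Proof of Lemma~\ref{lem:wick}]
Since $\Pi_r$ is an orthogonal projection, the variable to be estimated is
\[
 \av{(\varphi-\Pi_r\varphi)^2}_B-\E\av{(\Gamma-\Pi_r\Gamma)^2}_B .
\]
Insert $\varphi=\Gamma+\Psi$. By~\eqref{eq:holder}, the term quadratic in
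$\Psi$ has mean at most $Cr^{\alpha/2}$.

Let $n=r/\eps$. The form $-\Delta+\eps^2$ dominates the sum of the Neumann
Laplacians $-\Delta_q$ of the subsquares $q$ of side $r$. The covariance of
$\Gamma-\Pi_r\Gamma$ is therefore bounded by $\bigoplus_q(-\Delta_q)^{-1}$,
with the inverses taken on functions of mean zero. Since
$\Tr(-\Delta_q)^{-2}\le Cn^4$, the variance of
$\av{(\Gamma-\Pi_r\Gamma)^2}_B$ is at most $Cn^2/\#B=Cr^2/|B|\le Cr^2$.

For the cross term, write $1-\Pi_r=\sum_\rho(\Pi_{\rho/2}-\Pi_\rho)$, where
$\rho$ runs over the dyadic sides with $2\eps\le\rho\le r$. These are
mutually orthogonal projections. The Neumann comparison on squares of side
$\rho$, with the Poincar\'e inequality, gives
$\E((\Pi_{\rho/2}-\Pi_\rho)\Gamma)_x^2\le C$. By~\eqref{eq:holder}, the
corresponding second moment for $\Psi$ is at most $C\rho^{\alpha/2}$.
Hence
\[
 \E\bigl|\av{(\Gamma-\Pi_r\Gamma)(\Psi-\Pi_r\Psi)}_B\bigr|
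 \le C\sum_\rho\rho^{\alpha/4}\le Cr^{\alpha/4}.
\]
Finally, $(-\Delta+\eps^2)^{-1}\le\eps^{-2}$ gives
$\E(\Pi_r\Gamma)_x^2\le r^{-2}$. With~\eqref{eq:holder}, this bounds
$\sigma_r^2$ and the moments of $\Pi_r\varphi$.
\end{proof}

\end{document}
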